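\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\SLC}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\slc}{\mathfrak{sl}_2(\mathbb{C})}
\newcommand{\slo}{\mathfrak{sl}_2}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Syst}{\mathcal{S}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\QD}{\operatorname{QD}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
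\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Twist flows and the monodromy of holomorphic $\slo$-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Lin and Markovi\'c that each discrete faithful representation of a closed surface group in $\SLC$ arises from a holomorphic connection on the trivial bundle, over a set of Riemann surfaces which is dense in the moduli space. The proof extends to all non-elementary representations, and so determines which irreducible representations arise in this way. It uses Jenkins-Strebel differentials, Goldman's twist flows, and an averaging lemma for a linear ODE on a circle.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $\Sigma$ is a closed oriented surface of genus $g\ge 2$, and $n=3g-3$. We write $\Teich$ and $\M(\Sigma)$ for its Teichm\"uller and moduli spaces, and $\Rep$ for the $\SLC$-character variety of $\pi_1(\Sigma)$. The conjugacy classes of irreducible representations form a complex manifold $\Rep^s\subset\Rep$ of dimension $2n$.

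For $X\in\Teich$, let $\Omega^1(X)$ and $\QD(X)$ be the spaces of holomorphic 1-forms and holomorphic quadratic differentials. An $\slo$-system is a pair $(X,A)$ with $A\in\slo(\Omega^1(X))=\slc\otimes\Omega^1(X)$. Let $\Syst$ be the space of systems up to conjugation. Taking the monodromy of the flat connection $d+A$ on $X\times\C^2$ gives the Riemann-Hilbert map
$$
\RH:\Syst\to\Rep .
$$
Put $\Syst^s=\RH^{-1}(\Rep^s)$. For $U\subset\Teich$, let $\Syst_U$ be the set of systems with $X\in U$.

\subsection{Discrete faithful representations}
Our aim is a simple proof of the following result of Lin-Markovi\'c \cite[Theorem 1.1]{l-m}.

\begin{theorem}\label{thm-main}
If $\rho:\pi_1(\Sigma)\to\SLC$ is discrete and faithful, then $\rho\in\RH(\Syst^s)$, and the image of $\RH^{-1}(\rho)$ in $\M(\Sigma)$ is dense.
\end{theorem}

\begin{remark}
The first systems with Fuchsian monodromy were found by Biswas-Dumitrescu-Heller-Heller \cite{b-d-h-h}, using WKB analysis. The local behaviour of $\RH$ is studied in \cite{c-d-h-l} and \cite{m-t}.
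\end{remark}

The hypothesis on $\rho$ serves only to find a suitable pants decomposition, which we do by hand. Using the decomposition of Gallo-Kapovich-Marden \cite{g-k-m} instead, we obtain a complete description of $\RH(\Syst^s)$, which appears to be new. Recall that $\rho$ is elementary if it fixes a point of $\mathbb{H}^3$, or preserves a set of one or two points in $\CP$.

\begin{theorem}\label{thm-image}
An irreducible representation $\rho:\pi_1(\Sigma)\to\SLC$ lies in $\RH(\Syst^s)$ if and only if it is non-elementary. In this case the image of $\RH^{-1}(\rho)$ in $\M(\Sigma)$ is dense.
\end{theorem}

\subsection{The Margulis problem}
A system $(X,A)$ with monodromy $\rho$ has a holomorphic fundamental solution $Y:\wt X\to\SLC$ on the universal cover, with
\begin{equation}\label{eq-Y}
dY+AY=0,\qquad Y(\gamma p)=Y(p)\rho(\gamma)^{-1}\quad\text{for }\gamma\in\pi_1(\Sigma).
\end{equation}
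If $\rho$ embeds $\pi_1(\Sigma)$ in a co-compact lattice $\Lambda<\SLC$, then $Y$ descends to a non-constant holomorphic map $X\to\SLC/\Lambda$. So by Theorem \ref{thm-main}, in every genus in which $\Lambda$ has a surface subgroup, a dense set of Riemann surfaces admit such a map. Surface subgroups exist by Kahn-Markovi\'c \cite{k-m}. This is how \cite[Theorem 1.2]{l-m} answers the question of Ghys \cite{ghys} and Huckleberry-Winkelmann \cite{h-w} on curves of higher genus in $\SLC/\Lambda$. An earlier example of such a curve was given in \cite{b-d-h-h-1}.

\subsection{Large pieces of twist orbits}
Let $\gamma_1,\dots,\gamma_n$ be the curves of a pants decomposition of $\Sigma$, and define
$$
\chi=(\chi_1,\dots,\chi_n):\Rep^s\to\C^n,\qquad \chi_j(\sigma)=\tr\sigma(\gamma_j).
$$
For $w\in\C^n$, let $\Phi_w:\Rep^s\to\Rep^s$ be the time-one Hamiltonian flow of $\sum w_j\chi_j$ with respect to Goldman's holomorphic symplectic form $\xi$. These are the twist flows, recalled in Section \ref{section-twist}. From now on $X_0\in\Teich$ is a fixed surface, assumed to be non-hyperelliptic if $g\ge3$. Both theorems above rest on the following one.

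\begin{theorem}\label{thm-orbit}
Fix a pants decomposition, a neighbourhood $U\subset\Teich$ of $X_0$, a point $\tau\in(\C\setminus\{\pm2\})^n$, and $R>0$. Then there is $\sigma\in\Rep^s$ such that $\chi(\sigma)=\tau$, and
$$
\Phi_w(\sigma)\in\RH(\Syst_U)\qquad\text{whenever }\|w\|\le R.
$$
\end{theorem}

\subsection{The strategy}
For a suitable pants decomposition, the fibre of $\chi$ through $\rho$ is a single orbit of the twist flows, and Dehn twists act co-compactly on it. So a large enough piece of this orbit contains a mapping class group translate of $\rho$. This reduces Theorem \ref{thm-main} to Theorem \ref{thm-orbit}, which is proved in two steps.

\vskip .1cm\noindent
\textbf{Step 1: Choosing a ray.} We find $A\in\slo(\Omega^1(X_0))$ such that the pants curves are closed horizontal trajectories of $\det A$. Along these curves the flat sections of $d+tA$ oscillate, but do not grow as $t\to\infty$.

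\vskip .1cm\noindent
\textbf{Step 2: Rescaling.} We consider the systems $(X',tA')$ with $(X',A')$ at distance $O(1/t)$ from $(X_0,A)$, and magnify the coordinates by $t$. In the limit, $\xi$ becomes a constant symplectic form on $\C^{2n}$, and each $\chi_j$ becomes twice the cosine of an affine function. The limiting twist flows move along straight lines. Hence, for large $t$, twisting by a bounded amount changes the Riemann surface by only $O(1/t)$.

\begin{remark}
Three ideas are taken from \cite{l-m}: moving $\rho$ by a mapping class into the range of large systems near $X_0$, using the dominance of the determinant map, and controlling the complex structure along a lifted path by means of $\xi$. The two computations we share with that paper (Lemma \ref{lemma-det} and formula (\ref{eq-pairing})) are proved below, and none of its results is assumed. The link between Jenkins-Strebel differentials and complex Fenchel-Nielsen coordinates appears in Hollands-Neitzke \cite{h-n}.

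What is new is the rescaling limit, and the use of the fibres of $\chi$ in place of Hitchin fibres. This removes from the proof the non-abelian Hodge correspondence, the asymptotics of harmonic metrics and of the Hitchin metric, the Yau-Schwarz lemma, the Morgan-Shalen compactification, and the Kerckhoff-Masur-Smillie theorem. We do not reprove the intermediate result on Hitchin fibres \cite[Theorem 1.4]{l-m}.
\end{remark}

\subsection{Organisation of the paper}
Section \ref{section-twist} derives Theorems \ref{thm-main} and \ref{thm-image} from Theorem \ref{thm-orbit}. Step 1 is carried out in Section \ref{section-det}. The two limits in Step 2 are computed in Sections \ref{section-sympl} and \ref{section-WKB}, and Section \ref{section-end} combines them to prove Theorem \ref{thm-orbit}.

\section{Twist flows and Dehn twists}\label{section-twist}
In this section we assume Theorem \ref{thm-orbit} and deduce the other two theorems.

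\subsection{The Goldman form and the twist flows}
We use two classical facts. The first describes $\xi$ (see \cite{a-b}, \cite{goldman-84}). Let $d+C_z$ be a smooth family of flat $\SLC$-connections on $\Sigma\times\C^2$ with irreducible monodromy. Then the pullback of $\xi$ to the parameter space is
\begin{equation}\label{eq-goldman}
(u,v)\mapsto\int_\Sigma\tr(D_uC\wedge D_vC),
\end{equation}
where $D_u$ is the derivative in $z$ in the direction $u$.

The second describes the flows (see \cite{goldman-86}, and \cite[Section 2]{goldman-04} for $\SLC$). Let $\sigma\in\Rep^s$. An element $h\in\SLC$ commuting with $\sigma(\gamma_j)$ defines a parallel automorphism, over $\gamma_j$, of the flat bundle of $\sigma$. To \emph{twist} $\sigma$ by $h$ is to cut the bundle along $\gamma_j$ and reglue it by this automorphism. Goldman's theorem says that the Hamiltonian flow of $\chi_j$, at the complex time $w_j$, is the twist by
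\begin{equation}\label{eq-twist}
\exp\Big(w_j\big(\sigma(\gamma_j)-\tfrac12\chi_j(\sigma)I\big)\Big).
\end{equation}
(Sign conventions will play no role.) In particular these flows are complete, commute, and preserve $\chi$. The twist by $\sigma(\gamma_j)$ itself is the precomposition of $\sigma$ with a Dehn twist about $\gamma_j$.

\subsection{Adapted pants decompositions}

\begin{definition}
A pants decomposition is adapted to $\rho$ if $\rho$ is irreducible on each pair of pants, and each $\rho(\gamma_j)$ is loxodromic, that is, has an eigenvalue $m_j$ with $|m_j|>1$.
\end{definition}

The trace computation in the next proof is of the kind used in \cite[Section 2]{g-k-m}.

\begin{lemma}\label{lemma-pants}
A discrete faithful $\rho$ has an adapted pants decomposition.
\end{lemma}
\begin{proof}
A free group of rank two is not solvable, so $\rho$ is irreducible on every such subgroup, and in particular on every pair of pants. As $\pi_1(\Sigma)$ is torsion free, each non-trivial element has loxodromic or parabolic image. Start with any pants decomposition. It suffices to show that a parabolic curve $c$ in it can be replaced by a loxodromic one, keeping the other curves.

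Conjugate so that $\rho(c)=\pm\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$. The other curves cut out a one-holed torus or a four-holed sphere containing $c$. In the first case choose a simple loop $a$ in it crossing $c$ once, and put $c_k=ac^k$. In the second choose boundary loops $a,b$ on opposite sides of $c$ with $ab$ simple and crossing $c$ twice, and put $c_k=ac^kbc^{-k}$. In both cases $c_k$ is the image of $c_0$ under a power of the Dehn twist about $c$, so it can replace $c$ in the decomposition. The trace of $\rho(c_k)$ is, respectively,
$$
\pm k\,\rho(a)_{21}+O(1)\qquad\text{or}\qquad -k^2\rho(a)_{21}\,\rho(b)_{21}+O(k).
$$
The entries $\rho(a)_{21}$ and $\rho(b)_{21}$ are non-zero, because $\langle a,c\rangle$ and $\langle b,c\rangle$ are free of rank two. So $\rho(c_k)$ is loxodromic for large $k$.
\end{proof}

\begin{lemma}\label{lemma-cocompact}
Suppose the pants decomposition is adapted to $\rho$. There is $R>0$ such that for each $\sigma\in\Rep^s$ with $\chi(\sigma)=\chi(\rho)$ we have $\Phi_w(\sigma)=\rho\circ T$ for some $\|w\|\le R$ and some product $T$ of Dehn twists.
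\end{lemma}
\begin{proof}
Identify the centraliser of $\rho(\gamma_j)$ with $\C^*$ so that $\rho(\gamma_j)$ corresponds to $m_j$. For $h\in(\C^*)^n$, let $\rho_h$ be the result of twisting $\rho$ by $h_j$ along each $\gamma_j$.

By the Fricke-Vogt theorem (see \cite{goldman-09}), two representations of a pair of pants with the same three boundary traces are conjugate if one of them is irreducible. So the flat $\SLC$-bundles of $\sigma$ and $\rho$ are isomorphic over each pair of pants. The isomorphisms on the two sides of $\gamma_j$ differ by a parallel automorphism over $\gamma_j$. Hence $\sigma=\rho_h$ for some $h$.

By (\ref{eq-twist}), $\Phi_w$ multiplies $h_j$ by $\exp\big(w_j(m_j-m_j^{-1})/2\big)$. Choose $k_j\in\Z$ with $1\le|m_j^{k_j}/h_j|\le|m_j|$, and set
$$
w_j=\frac{2}{m_j-m_j^{-1}}\log\big(m_j^{k_j}/h_j\big),
$$
using the principal logarithm. Then $\|w\|$ is bounded in terms of $m_1,\dots,m_n$ alone. Moreover $\Phi_w(\sigma)$ is the twist of $\rho$ by the elements $\rho(\gamma_j)^{k_j}$, which has the form $\rho\circ T$.
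\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}\label{subsection-main}
Take an adapted pants decomposition, let $R$ be given by Lemma \ref{lemma-cocompact}, and put $\tau=\chi(\rho)$. Let $U$ be any neighbourhood of $X_0$. Applying Lemma \ref{lemma-cocompact} to the representation $\sigma$ from Theorem \ref{thm-orbit}, we find a mapping class $T$ and a system $(X,A)$ with
$$
X\in U,\qquad \RH(X,A)=\rho\circ T .
$$
After changing the marking of $X$ by $T^{-1}$, the same system has monodromy $\rho$, and the point of $\M(\Sigma)$ is unchanged. Since $U$ is arbitrary, and the permitted surfaces $X_0$ are dense in $\Teich$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm-image}}
Let $\rho:\pi_1(\Sigma)\to\SLC$ be non-elementary. By \cite[Part A]{g-k-m} there is a pants decomposition such that $\rho$ maps each pants group isomorphically onto a Schottky group. (For $\mathrm{PSL}_2(\C)$ this statement has exceptions in genus two, classified by Le Fils \cite{lefils}, but they do not lift to $\SLC$.) Such a decomposition is adapted, so Subsection \ref{subsection-main} applies unchanged.

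Conversely, suppose that $\rho=\RH(X,A)$ is irreducible and elementary. After conjugation, either $\rho$ is unitary, or its image consists of diagonal and antidiagonal matrices. Let $Y$ be as in (\ref{eq-Y}). In the first case the subharmonic function $\sum|Y_{ij}|^2$ descends to $X$, so it is constant. Then $Y$ is constant and $\rho$ is trivial. In the second case let $Y_1,Y_2$ be the columns of $Y$. For each row vector $v$, the square of the holomorphic function $(vY_1)(vY_2)$ descends to $X$. So the quadratic form $v\mapsto(vY_1)(vY_2)$ is constant on $\wt X$, and hence so are the two lines $\C Y_1$ and $\C Y_2$. No deck transformation can then exchange them, so $\rho$ is diagonal. Both cases contradict irreducibility. \qed

\section{A determinant with closed trajectories}\label{section-det}
The pants decomposition is now fixed and arbitrary. This section constructs the system about which we rescale. The map $\det:\slo(\Omega^1(X_0))\to\QD(X_0)$ is given by $\det A=-\frac12\tr(A^2)$, so its derivative at $A$ is $B\mapsto-\tr(AB)$.

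\begin{definition}
We call $A\in\slo(\Omega^1(X_0))$ regular if this derivative is surjective, and no line in $\C^2$ is invariant under all the values of $A$.
\end{definition}

A closed trajectory of $\phi\in\QD(X_0)$ of length $\ell$ is a simple closed curve $\gamma:\R/\ell\Z\to X_0$ with $\phi(\gamma')\equiv1$. Near $\gamma$ we use the branch of $\sqrt\phi$ with $\sqrt\phi(\gamma')=1$.

\begin{proposition}\label{prop-ray}
There is a regular $A$ such that $\phi=\det A$ satisfies:
\begin{itemize}
\item[(a)] after a homotopy, each $\gamma_j$ is a closed trajectory of $\phi$ of length $\ell_j\in2\pi\N$,
\item[(b)] the functionals $\psi\mapsto\int_{\gamma_j}\psi/\sqrt\phi$, $1\le j\le n$, form a basis of $\QD(X_0)^*$.
\end{itemize}
\end{proposition}

\subsection{Two standard lemmas}
The first lemma is a form of Max Noether's theorem (compare \cite[Claim 3.1]{l-m}). We include the classical argument.

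\begin{lemma}\label{lemma-det}
There is a non-zero polynomial $P$ on $\QD(X_0)$ such that every $\phi$ with $P(\phi)\ne0$ is the determinant of a regular $A$.
\end{lemma}
\begin{proof}
Write $\Omega=\Omega^1(X_0)$. There is $\alpha\in\Omega$ with $2g-2$ distinct zeros, any $g-1$ of which impose independent conditions on $\Omega$. This is clear for $g=2$, and for $g\ge3$ it is the general position theorem \cite[Chapter III, \S1]{a-c-g-h} applied to the canonical curve. Let $D$ consist of $g-2$ of these zeros, and let $\alpha,\beta$ be a basis of the forms vanishing on $D$. Then $\beta$ vanishes at none of the other $g$ zeros of $\alpha$. A relation $\alpha\varphi_1+\beta\varphi_2=0$ forces $\varphi_2$ to vanish at those $g$ points, so $\varphi_2\in\C\alpha$. Thus $\alpha\Omega+\beta\Omega$ has dimension $2g-1$, and its elements vanish on $D$. If $\delta\in\Omega$ has no zero on $D$, then the elements of $\delta\Omega$ take arbitrary values on $D$. Hence $\alpha\Omega+\beta\Omega+\delta\Omega$ has dimension at least $(2g-1)+(g-2)=n$. This says that $\det$ is a submersion at $\left[\begin{smallmatrix}\alpha&\beta\\ \delta&-\alpha\end{smallmatrix}\right]$.

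The matrix $\left[\begin{smallmatrix}0&\alpha\\ \beta&0\end{smallmatrix}\right]$ has no invariant line. Both conditions defining regularity are Zariski open, so the regular elements form a non-empty Zariski open set. Its image under $\det$ is open in the usual topology, and is constructible by Chevalley's theorem. So the image contains a non-empty Zariski open set.
\end{proof}

The second lemma is an instance of Riemann's bilinear relations.

\begin{lemma}\label{lemma-periods}
Suppose that $\gamma_1,\dots,\gamma_n$ are closed trajectories of $\phi\in\QD(X_0)$. If $\psi\in\QD(X_0)$ and $\int_{\gamma_j}\psi/\sqrt\phi=0$ for all $j$, then $\psi=0$.
\end{lemma}
\begin{proof}
Let $\wh X\to X_0$ be the smooth, possibly disconnected, double cover defined by $\sqrt\phi$. It is branched at the zeros of odd order. Each $\gamma_j$ has two closed lifts, over which the meromorphic 1-form $\eta=\psi/\sqrt\phi$ has integral zero. Cut $\wh X$ along all these lifts. We claim that each piece has genus zero, and that $\eta$ is holomorphic on it.

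By the Gauss-Bonnet formula, each pair of pants contains two zeros of $\phi$, counted with multiplicity. If they are simple, then its preimage is connected, with Euler characteristic $-4$ and six boundary curves, so it has genus zero. At the branch points $\eta$ is holomorphic, since $d\zeta/\sqrt\zeta=2\,d\sqrt\zeta$. If there is one double zero, then the cover is unbranched over this pair of pants and trivial over its boundary, so the preimage consists of two pairs of pants. On each of them $\eta$ has at most one pole, which is simple. Its residue vanishes because the boundary periods do. This proves the claim.

It follows that on each piece $Q$ we have $\eta=dh_Q$ for a holomorphic function $h_Q$. By Stokes' theorem,
$$
\int_{\wh X}\eta\wedge\overline\eta=\sum_Q\int_{\partial Q}h_Q\,\overline\eta .
$$
Each cutting curve occurs twice on the right, with opposite orientations. Along it the two primitives differ by a constant, and $\overline\eta$ has integral zero. So the sum vanishes, and $\eta=0$.
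\end{proof}

\subsection{Proof of Proposition \ref{prop-ray}}
We use the existence theorem for Jenkins-Strebel differentials: given disjoint, essential, pairwise non-homotopic simple closed curves on a closed Riemann surface, some holomorphic quadratic differential has a closed trajectory homotopic to each of them (see \cite[Theorem 21.1]{strebel}, \cite{h-m}, or \cite{wolf}). So we may assume that the $\gamma_j$ are closed trajectories of some $\phi_0\in\QD(X_0)$. For $\phi$ near $\phi_0$ define
$$
L(\phi)=(L_1(\phi),\dots,L_n(\phi)),\qquad L_j(\phi)=\int_{\gamma_j}\sqrt\phi .
$$
The derivative of $L_j$ at $\phi$ is $\psi\mapsto\frac12\int_{\gamma_j}\psi/\sqrt\phi$. By Lemma \ref{lemma-periods}, $L$ maps a neighbourhood of $\phi_0$ biholomorphically onto a small ball centred at $L(\phi_0)\in\R_{>0}^n$.

Suppose $\phi$ is close to $\phi_0$ and $L_j(\phi)$ is real. Fix $p_j\in\gamma_j$. On a thin annulus about $\gamma_j$ the function
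$$
E_\phi(p)=\exp\Big(\frac{2\pi i}{L_j(\phi)}\int_{p_j}^p\sqrt\phi\Big)
$$
is single valued and holomorphic. It is close to $E_{\phi_0}$, which is an embedding taking $\gamma_j$ to the unit circle. So, on a slightly thinner annulus, $E_\phi$ is an embedding whose image contains the unit circle. The preimage of this circle is a closed trajectory of $\phi$ of length $L_j(\phi)$, homotopic to $\gamma_j$ within the annulus.

The non-zero holomorphic function $P\circ L^{-1}$ cannot vanish at all real points of the ball. So we can choose $\phi$, as close to $\phi_0$ as we wish, with $P(\phi)\ne0$ and $L(\phi)\in(2\pi\Q)^n$. By Lemma \ref{lemma-det}, $\phi=\det A$ with $A$ regular. Multiplying $A$ by a positive integer multiplies the lengths of the trajectories by that integer, so we can arrange (a). Then (b) follows from Lemma \ref{lemma-periods}. \qed

\section{The rescaled symplectic form}\label{section-sympl}
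Fix $A$, $\phi$, and the trajectories $\gamma_j$ from Proposition \ref{prop-ray}. In this section we define the rescaled Riemann-Hilbert maps and compute the limit of $\xi$.

\subsection{The maps $F_t$}
By regularity and Proposition \ref{prop-ray}(b), there are $B_1,\dots,B_n\in\slo(\Omega^1(X_0))$ such that the differentials $\psi_k=-\tr(AB_k)$ satisfy
\begin{equation}\label{eq-dual}
\frac12\int_{\gamma_j}\frac{\psi_k}{\sqrt\phi}=\delta_{jk}.
\end{equation}
In particular the $\psi_k$ form a basis of $\QD(X_0)$.

Let $x\mapsto X_x$ be a holomorphic chart of $\Teich$ centred at $X_0$. The spaces $\Omega^1(X_x)$ form a holomorphic vector bundle, so $A$ and $B_k$ extend to holomorphic families $A(x),B_k(x)\in\slo(\Omega^1(X_x))$. Let $\BB_r\subset\C^n\times\C^n$ be the open ball of radius $r$ about $0$. For small $\epsilon>0$ and $z=(x,y)\in\BB_\epsilon$, put
$$
X_z=X_x,\qquad A_z=A(x)+\sum_k y_kB_k(x).
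$$
Choose a smooth trivialisation of the family $X_x$ which is the identity on $X_0$. Then $A_z$ becomes a smooth family of 1-forms on the fixed surface $X_0$. We write $\dot A(u)$ for its derivative at $z=0$ in the direction $u\in\C^{2n}$. This is real linear in $u$, and $\dot A(0,y)=\sum y_kB_k$.

Since $\CP$ is compact, we can decrease $\epsilon$ so that no $A_z$ has an invariant line. Then $d+tA_z$ has irreducible monodromy for all $t>0$. Indeed, a parallel line subbundle of $X_z\times\C^2$ is holomorphic of degree zero. The corresponding map $X_z\to\CP$ is therefore constant, and its value is a line invariant under $A_z$.

\begin{definition}
For each positive integer $t$ define
$$
F_t:\BB_{t\epsilon}\to\Rep^s,\qquad F_t(z)=\RH\big(X_{z/t},\,tA_{z/t}\big).
$$
\end{definition}
These maps are holomorphic, because solutions of a holomorphic linear ODE depend holomorphically on parameters. Their domains exhaust $\C^{2n}$.

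\subsection{The limit of $F_t^*\xi$}

\begin{proposition}\label{prop-form}
As $t\to\infty$, the forms $F_t^*\xi$ converge locally uniformly on $\C^{2n}$ to a complex symplectic form $\omega_0$ with constant coefficients.
\end{proposition}
\begin{proof}
Let $\omega=F_1^*\xi$. The derivative of $z\mapsto tA_{z/t}$ at $z$ equals the derivative of $z\mapsto A_z$ at $z/t$. So (\ref{eq-goldman}) gives $(F_t^*\xi)_z=\omega_{z/t}$ as bilinear forms on $\C^{2n}$. These converge to
$$
\omega_0(u,v)=\int_{X_0}\tr\big(\dot A(u)\wedge\dot A(v)\big).
$$

It remains to show that $\omega_0$ is non-degenerate. The subspace $\{x=0\}$ is isotropic, because the $B_k$ have type $(1,0)$. Let $u=(x,0)$ and $v=(0,y)$. In a holomorphic coordinate $\zeta$ on $X_0$, the form $A_z$ is a multiple of $d\zeta+\mu_z\,d\overline\zeta$, where $\mu_z$ is the Beltrami coefficient of $X_z$ and $\mu_0=0$. Differentiating gives $\dot A(u)^{0,1}=\dot\mu A$, where the Beltrami differential $\dot\mu$ represents the vector $x\in T_{X_0}\Teich$. Hence, as in \cite[Proposition 8.1]{l-m},
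\begin{equation}\label{eq-pairing}
\omega_0(u,v)=\sum_ky_k\int_{X_0}\tr(\dot\mu A\wedge B_k)=\int_{X_0}\dot\mu\,\Big(\sum_ky_k\psi_k\Big)\,d\zeta\wedge d\overline\zeta .
\end{equation}
Up to a non-zero constant this is the usual perfect pairing of $T_{X_0}\Teich$ with $\QD(X_0)$. So the isotropic subspace $\{x=0\}$ pairs perfectly with its complement $\{y=0\}$, and $\omega_0$ is non-degenerate.
\end{proof}

\section{WKB analysis along closed trajectories}\label{section-WKB}
We now compute the limits of the trace functions $f_j^t=\chi_j\circ F_t$.

\begin{proposition}\label{prop-trace}
There are constants $b_j\in\C$, and complex linear maps $\lambda_j:\C^{2n}\to\C$ with $\lambda_j(0,y)=y_j$, such that
$$
f^t_j\longrightarrow f_j=2\cos(b_j+\lambda_j)
$$
locally uniformly on $\C^{2n}$, as $t\to\infty$ through the integers.
\end{proposition}

\subsection{An averaging lemma}
The following is a simple case of the adiabatic theorem (compare \cite{kato}).

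\begin{lemma}\label{lemma-average}
Let $\ell\in2\pi\N$, and let $H:\R/\ell\Z\to\slc$ be smooth with $\det H\equiv1$. There is $b\in\C$ with the following property. Let $t$ be a positive integer, and let $K,E:\R/\ell\Z\to\slc$ be smooth with $\|K\|_{C^1}\le M$ and $\|E\|_{C^0}\le M/t$. Then the monodromy of $Y'+(tH+K+E)Y=0$ has trace
$$
2\cos\Big(b-\frac12\int_0^\ell\tr(HK)\,ds\Big)+O(1/t),
$$
where the implied constant depends only on $H$ and $M$.
\end{lemma}
\begin{proof}
The eigenvalues of $H$ are $\pm i$. The eigenlines form two complex line bundles over the circle, and these are trivial. So there is a smooth $G:\R/\ell\Z\to\SLC$ with $G^{-1}HG=J=\diag(i,-i)$. The matrix $C=G^{-1}G'+G^{-1}KG$ is traceless, and its diagonal part is $cJ$, where
$$
c=-\tfrac12\tr(JC)=-\tfrac12\tr(JG^{-1}G')-\tfrac12\tr(HK).
$$
Substitute $Y(s)=G(s)e^{-tsJ}Z(s)$, with $Z(0)=I$. As $e^{tsJ}$ is unitary, we get
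$$
Z'+\big(cJ+N+O(1/t)\big)Z=0,\qquad
N=\begin{bmatrix}0&C_{12}\,e^{2its}\\ C_{21}\,e^{-2its}&0\end{bmatrix}.
$$
The coefficients are bounded independently of $t$, and hence so are $Z$ and $Z'$ on $[0,\ell]$. Integration by parts then gives $\int_0^sNZ=O(1/t)$. Therefore
$$
Z(s)=I-\int_0^scJZ+O(1/t),\qquad 0\le s\le\ell,
$$
and Gronwall's inequality yields $Z(\ell)=\exp\big(-J\int_0^\ell c\big)+O(1/t)$. Since $G(\ell)=G(0)$ and $e^{-t\ell J}=I$, the monodromy is conjugate to $Z(\ell)$. The lemma follows with $b=-\frac12\int_0^\ell\tr(JG^{-1}G')\,ds$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-trace}}
By Taylor's formula,
$$
tA_{z/t}=tA+\dot A(z)+O(1/t),
$$
uniformly on $X_0$ and for $z$ in a compact set. Evaluate these forms on $\gamma_j'$, and put $H=A(\gamma_j')$ and $K_z=\dot A(z)(\gamma_j')$. Then $\det H=\phi(\gamma_j')=1$, so Lemma \ref{lemma-average} gives the stated convergence with the real linear map
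$$
\lambda_j(z)=-\frac12\int_0^{\ell_j}\tr(HK_z)\,ds .
$$
For $z=(0,y)$ we have $-\tr(HK_z)=\sum y_k\psi_k(\gamma_j')$, so $\lambda_j(0,y)=y_j$ by (\ref{eq-dual}). Finally, $f_j$ is holomorphic, being a locally uniform limit of holomorphic functions. Its differential is $-2\sin(b_j+\lambda_j)\,\lambda_j$, and the sine is not identically zero. So $\lambda_j$ is complex linear. \qed

\section{Proof of Theorem \ref{thm-orbit}}\label{section-end}
All the objects in Propositions \ref{prop-form} and \ref{prop-trace} are holomorphic, so their derivatives converge as well.

\subsection{Matching the traces}
Choose $y^*\in\C^n$ with $2\cos(b_j+y_j^*)=\tau_j$ for all $j$, and put $z^*=(0,y^*)$. As $\tau_j\ne\pm2$, we have
\begin{equation}\label{eq-sin}
\sin\big(b_j+\lambda_j(z^*)\big)\ne0,\qquad 1\le j\le n.
\end{equation}
Thus the map $y\mapsto(f_j(0,y))_j=(2\cos(b_j+y_j))_j$ takes the value $\tau$ at $y^*$, and has invertible derivative there. By the inverse function theorem, such a solution persists under $C^1$-small perturbations. So for large $t$ there are points $z_t\to z^*$ with $f_j^t(z_t)=\tau_j$ for all $j$. Put $\sigma_t=F_t(z_t)$, so that $\chi(\sigma_t)=\tau$.

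\subsection{Lifting the twist flows}
On any given ball, $F_t^*\xi$ is non-degenerate for large $t$ by Proposition \ref{prop-form}. As $\dim\Rep^s=2n$, the map $F_t$ is then a local symplectomorphism on this ball. It therefore carries the Hamiltonian vector field $V_j^t$ of $f_j^t$, taken with respect to $F_t^*\xi$, to the Hamiltonian vector field of $\chi_j$. By the two propositions,
$$
V_j^t\longrightarrow V_j=-2\sin(b_j+\lambda_j)\,e_j
$$
locally uniformly, where the constant vector $e_j$ is the Hamiltonian vector field of $\lambda_j$ with respect to $\omega_0$.

The twist flows preserve $\chi$, so $df_k^t(V_j^t)=0$ for all $j,k$. Passing to the limit at $z^*$ and using (\ref{eq-sin}), we get $\lambda_k(e_j)=0$. Hence each $V_j$ is constant on the affine space $z^*+\operatorname{span}(e_1,\dots,e_n)$, and tangent to it. The trajectory of $\sum w_jV_j$ starting at $z^*$ is therefore the straight line
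$$
s\mapsto z^*+s\sum_jw_jV_j(z^*).
$$
Choose $r$ so that $\BB_r$ contains these points for all $0\le s\le1$ and $\|w\|\le R$. Solutions of an ODE depend continuously on the vector field and the initial point. So for all large $t$, and all $\|w\|\le R$, the trajectory of $\sum w_jV_j^t$ starting at $z_t$ exists for $0\le s\le1$ and stays in $\BB_r$. Its image under $F_t$ is the path $s\mapsto\Phi_{sw}(\sigma_t)$. Thus
$$
\Phi_w(\sigma_t)\in F_t(\BB_r)\qquad\text{whenever }\|w\|\le R.
$$
Finally, for large $t$ we have $X_{z/t}\in U$ for all $z\in\BB_r$, so $F_t(\BB_r)\subset\RH(\Syst_U)$. The theorem holds with $\sigma=\sigma_t$. \qed

\end{document}
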